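\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\def\bR{{\mathbf{R}}}
\def\cF{{\cal F}}
\def\cI{{\cal I}}
\def\cT{{\cal T}}
\def\Pref{{\hbox{\rm Pref}}}
\def\Res{{\hbox{\rm Res}}}

\begin{document}
\title{Certifying Minima of Submodular Functions with $O(n\log n)$ Function Values by Decomposition of Base Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard proof that a set minimizes a submodular function on $n$ elements is Edmonds' certificate, a convex combination of up to $n$ greedy vertices of the base polytope. Checking it takes on the order of $n^2$ function values, and to our knowledge no general certificate with $o(n^2)$ values was available. We show that $n\log_2n+3n$ values suffice for every real-valued submodular function. Since $n$ values are necessary, this determines the certificate complexity of submodular minimization up to a logarithmic factor. Our certificate is of Edmonds' form and can be found in strongly polynomial time. For certificates of this form we prove the matching lower bound $n\log_2n$. The proof is by {\sl decomposition}: a master problem on two copies of the base polytope splits the task into induced tasks of half the dimension, whose certificates are passed back without loss. The bound extends to sums of submodular functions and to convex problems on intersections of base polytopes.
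\end{abstract}

\section{Introduction}
This paper concerns Submodular Function Minimization (SFM) in the value oracle model. A function $f:2^V\to\bR$, $|V|=n$, is {\sl submodular} if $f(S)+f(T)\geq f(S\cup T)+f(S\cap T)$ for all $S,T\subset V$. Throughout, submodular functions are normalized by $f(\emptyset)=0$. We ask how many values of $f$ one must exhibit in order to {\sl prove} that a set is a minimizer.

Call a family $\cF$ of subsets of $V$ {\sl certifying} for $f$ if some $X\in\cF\cup\{\emptyset\}$ minimizes every submodular function which agrees with $f$ on $\cF$. Let $C(n)$ be the worst-case size of the smallest certifying family. This is the certificate complexity, or nondeterministic query complexity, of SFM. It matters for several reasons:
\begin{itemize}
\item the sets queried by a deterministic or zero-error algorithm, together with its output, form a certifying family, so $C(n)=\Omega(n^2)$ would rule out subquadratic algorithms of these kinds;
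\item the combinatorial algorithms \cite{Cun,IFF,Sch} are built around Edmonds' certificate, and its quadratic size is a standard reason to suspect a quadratic barrier (cf.\ \cite{LSW,CLSW});
\item any lower bound obtained by fixing one function and perturbing it away from the queried sets is at most $C(n)$. The cut dimension method \cite{GPRW} is of this type.
\end{itemize}
The bound $C(n)\leq n^2$ follows from the min-max theorem of Edmonds \cite{Ed} and Carath\'eodory's theorem (see \cite{BCT,Cun}), and we know of no published improvement. The lower bounds on $C(n)$ are linear \cite{Har,GPRW}. For algorithms, $O(n^2\log n)$ queries suffice \cite{Jiang}, and deterministic algorithms need $\Omega(n\log n)$ queries, by an adaptive adversary argument \cite{CGJS}; see \cite{JNS} for a recent account. Smaller bounds are known for graphs. The cut dimension of minimum $s$--$t$ cuts is at most $n+1$ \cite{GPRW}, and Lee \cite{Lee} has recently found near-linear certificates for the global minimum cut of a weighted graph.

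The goal of this paper is to show that near-linear certificates exist for {\sl all} submodular functions:
\begin{equation}\label{mainbound}
n\leq C(n)\leq n\log_2n+3n.
\end{equation}
The bound does not depend on the magnitude of the values of $f$. For certificates of Edmonds' form, we show that the worst-case size is $n\log_2n+O(n)$, leading constant included.

Our construction resembles the decomposition scheme which Cox, Juditsky and Nemirovski \cite{CJN} developed for saddle point problems on domains given by Linear Minimization Oracles (LMO). In that scheme one introduces a master problem with additional variables and solves an easier problem induced by it. The resulting convex combination of oracle answers is then carried, through the master problem, to the problem of interest. Our construction runs as follows.
\begin{quote}
The base polytope $B(f)$ has an LMO, the greedy algorithm, which evaluates $f$ on the $n$ prefixes of an ordering of $V$. To certify a minimum, it suffices to write a certain point $p\in B(f)$ as a convex combination of answers of this oracle. In general $n$ answers are needed, so the orderings must share most of their prefixes.

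We pass to the master problem
$$
\hbox{find }x_+,x_-\in B(f)\hbox{ such that }x_++x_-=2p.
$$
It has a solution in which {\sl both} points lie on faces of at most half the dimension, rounded up. A face of $B(f)$ is a product of base polytopes of induced functions on the blocks of an ordered partition of $V$. We represent $x_+$ and $x_-$ block by block, recursively, and concatenate the orderings. The choices made inside one block do not affect the prefixes used by another, so the costs of the blocks add up. The dimensions of the induced problems sum to at most the original one. Hence each of the roughly $\log_2n$ levels of the recursion costs at most $n$ new sets.
\end{quote}
The existence of a balanced solution to the master problem is a known fact about arbitrary polytopes. It is the two-point case of the barycenter theorems of Barba et al.\ \cite{Barba}, Dobbins \cite{Dob}, and Dobbins and Frick \cite{DF}. We include an elementary proof, which we also turn into an algorithm. The structure of the faces of $B(f)$ is classical \cite{Fuj}. Our contribution is the recursion which combines these facts, the resulting bounds, and the matching lower bound.

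Two limitations should be stated. We bound the number of values needed to {\sl check} a certificate, and our procedure for {\sl finding} it is not faster than existing SFM algorithms. Also, the logarithmic gap in (\ref{mainbound}) is closed only for certificates of Edmonds' form.

Section \ref{sec:dec} develops the decomposition and applies it to SFM. Section \ref{sec:several} treats problems involving several submodular functions. The remaining proofs, including the polynomial time construction, are in the Appendix.

\section{Decomposition of Base Polytopes}\label{sec:dec}
\subsection{Situation}
Let $f$ be a submodular function on a set $V$ of $n\geq1$ elements. For $x\in\bR^V$ we write $x(S)=\sum_{v\in S}x_v$ and $x^-(V)=\sum_{v\in V}\min[x_v,0]$. We work with
\begin{enumerate}
\item the {\sl base polytope}
$$
B(f)=\{x\in\bR^V:\ x(S)\leq f(S)\ \forall S\subset V,\ \ x(V)=f(V)\};
$$
\item the {\sl greedy vectors}. An ordering $\pi=(v_1,...,v_n)$ of $V$ has the {\sl prefixes} $\{v_1,...,v_i\}$, $1\leq i\leq n$, and defines $g(f,\pi)\in\bR^V$ by
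$$
g(f,\pi)_{v_i}=f(\{v_1,...,v_i\})-f(\{v_1,...,v_{i-1}\}).
$$
\end{enumerate}
We use two theorems of Edmonds \cite{Ed}.
\begin{itemize}
\item[{\bf E1.}] $B(f)$ is the convex hull of the greedy vectors. If $\pi$ lists the elements in nonincreasing order of $c_v$, then $g(f,\pi)$ maximizes $\langle c,x\rangle$ over $B(f)$.
\item[{\bf E2.}] $\min_{S\subset V}f(S)=\max_{x\in B(f)}x^-(V)$.
\end{itemize}
Thus SFM is the bilinear saddle point problem $\min_{y\in[0,1]^V}\max_{x\in B(f)}\langle x,y\rangle$, and {\bf E1} provides an LMO for $B(f)$.

\subsection{Induced functions}\label{sec:ind}
For $x\in B(f)$, let $\cT(x)=\{S:x(S)=f(S)\}$ be the family of {\sl tight} sets, and put
$$
L(x)=\{z\in\bR^V:\ z(S)=0\ \forall S\in\cT(x)\},\qquad d(x)=\dim L(x).
$$
Thus $d(x)$ is the dimension of the smallest face of $B(f)$ containing $x$. Since $V$ is tight, $L(x)$ lies in the hyperplane $\{z:z(V)=0\}$.

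Select an inclusion-maximal chain of tight sets
$$
\emptyset=S_0\subsetneq S_1\subsetneq...\subsetneq S_k=V.
$$
We call $C_j=S_j\setminus S_{j-1}$ the {\sl blocks} of $x$, and denote by $x^j$ the restriction of $x$ to $C_j$. The {\sl induced functions} are
$$
f_j(A)=f(S_{j-1}\cup A)-f(S_{j-1}),\qquad A\subset C_j.
$$
They are clearly submodular. The following facts are standard.

\begin{lemma}\label{lem:blocks}
One has $x^j\in B(f_j)$ for all $j$, and $L(x)=\{z:z(C_j)=0,\ 1\leq j\leq k\}$. In particular,
\begin{equation}\label{dimsum}
d(x)=\sum_{j=1}^k(|C_j|-1).
\end{equation}
\end{lemma}

\subsection{The master problem}\label{sec:master}
Fix $p\in B(f)$ and put $D=n-1$. Writing $x_\pm=p\pm q$, we identify the solutions to the master problem with the points of the polytope
$$
P=\{q\in\bR^V:\ p+q\in B(f),\ \ p-q\in B(f)\}.
$$
This polytope contains $0$ and satisfies $P=-P$. For $q\in P$ let $d_\pm(q)=d(p\pm q)$, and let $\delta(q)$ be the dimension of the smallest face of $P$ containing $q$.

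The constraints of $P$ active at $q$ correspond to the sets in $\cT(p+q)$ and $\cT(p-q)$. Therefore the direction space of that face is $L(p+q)\cap L(p-q)$. Both subspaces lie in a common space of dimension $D$, whence
\begin{equation}\label{dimineq}
d_+(q)+d_-(q)\leq D+\delta(q).
\end{equation}
Call a vertex $q$ of $P$ {\sl positive} if $d_+(q)>\lceil D/2\rceil$, {\sl negative} if $d_-(q)>\lceil D/2\rceil$, and {\sl balanced} if it is neither. By (\ref{dimineq}), no vertex is both positive and negative. Note that $q$ is positive if and only if $-q$ is negative.

\begin{lemma}[cf.\ \cite{Barba,Dob,DF}]\label{lem:half}
No edge of $P$ joins a positive vertex to a negative one. Consequently, $P$ has a balanced vertex $q$, and for this vertex
\begin{equation}\label{balanced}
d_+(q)+d_-(q)\leq D,\qquad \max[d_+(q),d_-(q)]\leq\lceil D/2\rceil.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that a positive vertex $q'$ and a negative vertex $q''$ are the ends of an edge, and let $\bar q$ be its midpoint. The point $p+\bar q$ is the average of $p+q'$ and $p+q''$, which both belong to $B(f)$. So every set tight at $p+\bar q$ is tight at $p+q'$, and
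$$
d_+(\bar q)\geq d_+(q')\geq\lceil D/2\rceil+1.
$$
In the same way, $d_-(\bar q)\geq d_-(q'')\geq\lceil D/2\rceil+1$. Thus $d_+(\bar q)+d_-(\bar q)\geq D+2$. This contradicts (\ref{dimineq}), since $\delta(\bar q)=1$.

Now take any vertex of $P$. If it is not balanced, then it and its opposite are of different kinds. The graph of a polytope is connected, and by what we have just proved, a path between these two vertices contains a balanced vertex $q$. The first inequality in (\ref{balanced}) is (\ref{dimineq}) with $\delta(q)=0$.
\end{proof}

\subsection{Main Result}
\subsubsection{Preliminaries: protocols, certificates, residuals}
We adapt the terminology of \cite{NOR,CJN}. A {\sl protocol} is a list $\cI=(\pi_1,...,\pi_t)$ of orderings of $V$, that is, of calls to the LMO. An {\sl accuracy certificate} for $\cI$ is a probability vector $\lambda\in\bR^t$. The pair $(\cI,\lambda)$ {\sl represents} the point
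$$
x(f,\cI,\lambda)=\sum_{i=1}^t\lambda_i\,g(f,\pi_i)\in B(f).
$$
Its {\sl residual} at a set $X$ is
$$
\Res(\cI,\lambda|X)=f(X)-x(f,\cI,\lambda)^-(V).
$$
Let $\Pref(\cI)$ be the family of distinct prefixes of $\pi_1,...,\pi_t$. The {\sl cost} of $\cI$ is $|\Pref(\cI)|$, the number of values of $f$ needed to compute all its greedy vectors. The classical argument behind Edmonds' certificate is this.

\begin{proposition}\label{prop:sound}
Let a submodular function $f'$ agree with $f$ on $\Pref(\cI)$. Then $x(f,\cI,\lambda)\in B(f')$. If also $f'(X)=f(X)$, then
$$
f'(X)-\min f'\leq\Res(\cI,\lambda|X).
$$
\end{proposition}
Indeed, $g(f',\pi_i)=g(f,\pi_i)$ for all $i$, so $x:=x(f,\cI,\lambda)$ belongs to $B(f')$ by {\bf E1}. Hence $f'(S)\geq x(S)\geq x^-(V)$ for every $S$. \qed

\medskip
For $x\in B(f)$, let $N(f,x)$ be the least cost of a protocol which, with some accuracy certificate, represents $x$. The next lemma carries representations from the induced problems to the master problem, and from there to the problem of interest.

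\begin{lemma}\label{lem:transfer}
{\rm (i)} In the notation of section \ref{sec:ind}, $N(f,x)\leq\sum_{j=1}^kN(f_j,x^j)$.

{\rm (ii)} For $x_+,x_-\in B(f)$ one has
$$
N\big(f,\tfrac12(x_++x_-)\big)\leq N(f,x_+)+N(f,x_-)-1.
$$
\end{lemma}
\begin{proof}
(i) Let $(\cI^j,\lambda^j)$ represent $x^j\in B(f_j)$. Pick one ordering $\pi^j$ from each $\cI^j$, and let $\pi$ be the concatenation $(\pi^1,...,\pi^k)$. The prefixes of $\pi$ are the sets $S_{j-1}\cup A$, where $A$ is a prefix of $\pi^j$. By the definition of $f_j$, the restriction of $g(f,\pi)$ to $C_j$ is $g(f_j,\pi^j)$.

Now pick $(\pi^1,...,\pi^k)$ at random from any joint distribution with marginals $\lambda^1,...,\lambda^k$. The expectation of $g(f,\pi)$ equals $x^j$ on $C_j$ for each $j$, so it equals $x$. All prefixes which can occur belong to the family
$$
\{S_{j-1}\cup A:\ 1\leq j\leq k,\ A\in\Pref(\cI^j)\},
$$
which has $\sum_j|\Pref(\cI^j)|$ members.

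(ii) Join the two protocols and halve all weights. The prefix $V$ is common to both.
\end{proof}

\subsubsection{Main Result}
Put $\ell(0)=0$ and $\ell(D)=\lceil\log_2D\rceil+1$ for $D\geq1$. The function $\ell$ is nondecreasing, and $\ell(\lceil D/2\rceil)=\ell(D)-1$ for $D\geq2$.

\begin{proposition}\label{prop:main}
For every submodular function $f$ on $n$ elements and every $p\in B(f)$,
\begin{equation}\label{Nbound}
N(f,p)\leq n+(n-1)\,\ell(n-1)\leq n\log_2n+3n-2.
\end{equation}
Given $p$, a representation satisfying this bound and using at most $n$ orderings can be found with a number of arithmetic operations and evaluations of $f$ which is polynomial in $n$.
\end{proposition}
\begin{proof}
We prove the first inequality by induction on $D=n-1$. For $D=0$ the only prefix is $V$. For $D=1$ there are just three nonempty subsets of $V$, and the bound equals $3$.

Let $D\geq2$, and let $q$ be the vertex given by Lemma \ref{lem:half}. Let $x$ be either of the points $p\pm q$, with blocks $C_1,...,C_k$. By (\ref{dimsum}) and (\ref{balanced}), every block satisfies
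$$
|C_j|-1\leq\lceil D/2\rceil<D.
$$
So the inductive hypothesis applies to $f_j$ and $x^j$, and $\ell(|C_j|-1)\leq\ell(D)-1$. Lemma \ref{lem:transfer}.i and (\ref{dimsum}) give
$$
N(f,x)\leq\sum_{j=1}^k\big[|C_j|+(|C_j|-1)(\ell(D)-1)\big]=n+(\ell(D)-1)\,d(x).
$$
By Lemma \ref{lem:transfer}.ii and (\ref{balanced}),
\begin{eqnarray*}
N(f,p)&\leq&2n-1+(\ell(D)-1)\,[d_+(q)+d_-(q)]\\
&\leq&2n-1+(\ell(D)-1)D\ =\ n+D\,\ell(D).
\end{eqnarray*}
The induction is complete. The second inequality in (\ref{Nbound}) follows from $\ell(n-1)\leq\log_2n+2$.

The greedy vectors lie in an affine space of dimension $n-1$. By Carath\'eodory's theorem, all but $n$ of the orderings can be discarded, and this does not increase the cost. The computational claim is proved in section \ref{app:alg}.
\end{proof}

\subsection{Application: the certificate complexity of SFM}
\subsubsection{Upper bound}
\begin{proposition}\label{prop:cert}
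Let $f$ be a submodular function on $n$ elements, and let $X$ minimize $f$. There are a protocol $\cI$ and an accuracy certificate $\lambda$ such that $\Res(\cI,\lambda|X)=0$ and
$$
|\Pref(\cI)\cup\{X\}|\leq n\log_2n+3n.
$$
The family $\Pref(\cI)\cup\{X\}$ is certifying for $f$. It can be found in strongly polynomial time.
\end{proposition}
\begin{proof}
By {\bf E2} there is $p\in B(f)$ with $p^-(V)=f(X)$. Schrijver's algorithm \cite{Sch} finds such a point, along with a minimizer, in strongly polynomial time. Represent $p$ as in Proposition \ref{prop:main} and apply Proposition \ref{prop:sound}.
\end{proof}

\subsubsection{Lower bounds}
Consider the submodular function
\begin{equation}\label{f0}
f_0(\emptyset)=0,\qquad f_0(S)=1-|S|/n\quad(S\neq\emptyset),
\end{equation}
whose minimum is $0$.

\begin{proposition}\label{prop:lower}
{\rm (i)} Every certifying family for the function $f\equiv0$ has at least $n$ members.

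{\rm (ii)} If $\Res(\cI,\lambda|X)<1/n$ for the function $f_0$ and some set $X$, then
$$
|\Pref(\cI)|\geq n\log_2n+1.
$$
\end{proposition}
Propositions \ref{prop:cert} and \ref{prop:lower}.i prove (\ref{mainbound}). By Propositions \ref{prop:cert} and \ref{prop:lower}.ii, the worst-case cost of the cheapest certificate of Edmonds' form is $n\log_2n+O(n)$.

\subsubsection{Illustration}
Let $n=2^r$ and $V=\{1,...,n\}$, and let $f=f_0$. Here
$$
g(f_0,\pi)=e_{v_1}-\tfrac1n[1;...;1],
$$
where $v_1$ is the first element of $\pi$ and $e_v$ are the standard basis vectors. So $B(f_0)$ is a simplex, and the only point with zero residual is its center $p=0$. All $n$ vertices are needed to represent it. If the $n$ orderings are the cyclic shifts of $(1,...,n)$, the cost is $n^2-n+1$.

The master problem suggests a better choice. The center is the midpoint of the centers of the two faces spanned by the left and the right half of $V$, and the same is true within each half. This leads to the following ordering $\pi_v$. It starts with $v$. Then, for $j=1,...,r$, it lists in increasing order the remaining elements of the dyadic interval of length $2^j$ containing $v$.

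Each dyadic interval of length $2^j\geq2$ contributes $2^j-1$ prefixes: these consist of one of its halves and a nonempty initial part of the other half. The total cost is
$$
n+\sum_{j=1}^r\frac{n}{2^j}(2^j-1)=n\log_2n+1,
$$
so the bound of Proposition \ref{prop:lower}.ii is attained.

\begin{remark}\label{rem:gap}
{\rm Proposition \ref{prop:lower}.ii does not extend to arbitrary certifying families for $f_0$. If a submodular $f'$ agrees with $f_0$ on $V$ and on all sets $\{v\}$ and $V\setminus\{v\}$, then $f'(S)+|S|/n$ is nondecreasing and equals $1$ on singletons. Hence $f'\geq0$, and $2n+1$ values suffice. We do not know whether some other function requires $\Omega(n\log n)$ values in every certifying family.}
\end{remark}

\section{From One Submodular Function to Several}\label{sec:several}
\subsection{Sums of submodular functions}
\subsubsection{Situation}
Let $V_1,...,V_m$ be nonempty subsets of $V$, let $h_i$ be a submodular function on $V_i$, and let
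$$
f(S)=\sum_{i=1}^mh_i(S\cap V_i).
$$
Each $h_i$ now has its own oracle, and we count the values of the individual terms. A collection of such values is {\sl certifying} if one and the same set minimizes the sum for all submodular $h_1',...,h_m'$ consistent with them.

We regard $B(h_i)$ as a subset of $\bR^V$ by padding with zeros. By {\bf E1}, the polytopes $B(f)$ and $\sum_iB(h_i)$ have the same support function, so they coincide.

\subsubsection{Main Result}
\begin{proposition}\label{prop:sum}
There is a certifying collection of at most
$$
\sum_{i=1}^m|V_i|+m+(n-1)\,\ell(n-1)
$$
values. When all $h_i\equiv0$, at least $\sum_i|V_i|$ values are necessary.
\end{proposition}
\begin{proof}
Let $X$ minimize $f$, and let $p\in B(f)$ satisfy $p^-(V)=f(X)$. The master polytope is now
$$
\Big\{(x_1,...,x_m):\ x_i\in B(h_i),\ \sum_ix_i=p\Big\}.
$$
Take one of its vertices. We argue as in the Shapley--Folkman lemma. If $z_i\in L(x_i)$ and $\sum_iz_i=0$, then both points $(x_i\pm\epsilon z_i)_{i\leq m}$ belong to the master polytope for small $\epsilon>0$. Hence all $z_i$ vanish. The subspaces $L(x_i)$ are therefore linearly independent. They lie in $\{z:z(V)=0\}$, so $\sum_id(x_i)\leq n-1$.

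Apply Proposition \ref{prop:main} to each block of $x_i$. By Lemma \ref{lem:transfer}.i and (\ref{dimsum}),
$$
N(h_i,x_i)\leq|V_i|+d(x_i)\,\ell(n-1).
$$
Reveal the values of each $h_i$ on the corresponding prefixes and on $X\cap V_i$. Their total number is within the stated bound. For consistent $h_i'$, Proposition \ref{prop:sound} gives $x_i\in B(h_i')$. Thus, for every $S$,
$$
\sum_ih_i'(S\cap V_i)\geq p(S)\geq p^-(V)=\sum_ih_i'(X\cap V_i).
$$

For the lower bound, suppose that fewer than $|V_i|$ values of some $h_i$ are revealed. Then some nonzero $a\in\bR^{V_i}$ satisfies $a(S)=0$ on all the revealed sets. Both $a$ and $-a$ are consistent choices for $h_i'$, the other terms remaining zero. Their minimizers differ on any element $v$ with $a_v\neq0$, so the collection is not certifying.
\end{proof}
In particular, when $\sum_i|V_i|\geq n\log_2n$, the bound is optimal up to a constant factor.

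\subsection{Convex problems on intersections of base polytopes}
Let $h_1,...,h_m$ be submodular functions on $V$ given by oracles. Let a convex function $\varphi:\bR^V\to\bR$ and a polyhedron $Q\subset\bR^V$ be known explicitly. Consider a feasible problem
\begin{equation}\label{convex}
\min\{\varphi(x):\ x\in Q\cap B(h_1)\cap...\cap B(h_m)\}.
\end{equation}
Examples are the minimum norm point problem ($m=1$) and weighted intersection of two base polytopes ($m=2$).

\begin{proposition}
Let $x_*$ be an optimal solution to {\rm (\ref{convex})}. One can reveal at most $n\log_2n+4n$ values of each $h_i$ so that $x_*$ remains feasible and optimal for all submodular $h_1',...,h_m'$ consistent with these values.
\end{proposition}
\begin{proof}
All constraints are polyhedral, so the optimality conditions provide vectors $c_1,...,c_m$ with two properties: $x_*$ maximizes $\langle c_i,x\rangle$ over $B(h_i)$ for each $i$, and $x_*$ minimizes $\varphi(x)+\sum_i\langle c_i,x\rangle$ over $Q$.

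For each $i$, reveal $h_i$ on the prefixes of a representation of $x_*$ given by Proposition \ref{prop:main}. Reveal it also on the $n$ prefixes of an ordering $\pi_i$ which sorts $c_i$ as in {\bf E1}. For consistent $h_i'$ we have $x_*\in B(h_i')$ by Proposition \ref{prop:sound}. By {\bf E1}, every $x\in B(h_i')$ satisfies
$$
\langle c_i,x\rangle\leq\langle c_i,g(h_i',\pi_i)\rangle=\langle c_i,g(h_i,\pi_i)\rangle=\langle c_i,x_*\rangle.
$$
Hence every feasible solution $x$ to the new problem satisfies
$$
\varphi(x)\geq\varphi(x_*)+\sum_i\langle c_i,x_*-x\rangle\geq\varphi(x_*).\qedhere
$$
\end{proof}

\subsection{Relation to \cite{CJN}}
In \cite{CJN}, the master problem is chosen so that an induced problem has a small or otherwise convenient domain, and certificates are transferred once. The resulting solution is a short combination of LMO answers, which can be shortened further by Carath\'eodory's theorem. For base polytopes, this kind of compression stops at $n$ answers, and so at about $n^2$ function values.

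The present construction differs in two respects. The induced problems belong to the same class as the original one, which allows for recursion. And the quantity tracked through the transfer is the number of distinct function values behind the LMO answers. Lemma \ref{lem:transfer} shows that this quantity is subadditive, and Lemma \ref{lem:half} keeps the recursion shallow.

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{lem:blocks}}
For $A\subset C_j$, tightness of $S_{j-1}$ gives
$$
x(A)=x(S_{j-1}\cup A)-f(S_{j-1})\leq f_j(A),
$$
with equality for $A=C_j$. Thus $x^j\in B(f_j)$.

The function $S\mapsto f(S)-x(S)$ is submodular and nonnegative. So the family $\cT(x)$ of its zeros is closed under union and intersection. If a tight set $T$ contained a nonempty proper part of $C_j$, then $S_{j-1}\cup(T\cap S_j)$ would be a tight set strictly between $S_{j-1}$ and $S_j$. This is impossible, since the chain is maximal. Hence every tight set is a union of blocks.

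Conversely, every block is a difference of two nested tight sets. So the indicator vectors of the tight sets and those of the blocks span the same space, and the description of $L(x)$ follows. \qed

\subsection{Proof of Proposition \ref{prop:lower}}
(i) If $|\cF|<n$, there is a nonzero $a\in\bR^V$ with $a(S)=0$ for all $S\in\cF$. Changing its sign if necessary, we may assume that $a$ has a negative entry. The submodular function $S\mapsto a(S)$ agrees with $f$ on $\cF$ and has a negative minimum. It is not minimized by any member of $\cF\cup\{\emptyset\}$.

(ii) Let $x=x(f_0,\cI,\lambda)$. If an element $v$ comes first in none of the orderings, then $x_v=-1/n$. In this case $\Res(\cI,\lambda|X)\geq f_0(X)+1/n\geq1/n$, contrary to the assumption. So $\Pref(\cI)$ contains all singletons.

For each prefix $S\neq V$, fix a {\sl parent}: a member of $\Pref(\cI)$ obtained from $S$ by adding one element. Following the parents from the $n$ singletons, we get a tree with root $V$ whose leaves are the singletons. For a node $S$, let $\nu(S)$ be the number of nodes in its subtree, and let $\mu(S)$ be the number of leaves in it. Each of these leaves is contained in $S$, so $\mu(S)\leq|S|$. We claim that
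\begin{equation}\label{treebound}
\nu(S)\geq\mu(S)\log_2\mu(S)+|S|-\mu(S)+1.
\end{equation}
For a leaf, both sides equal $1$. Let $S$ have $r\geq1$ children which satisfy (\ref{treebound}), with $\mu_1,...,\mu_r$ leaves, and put $\mu=\mu(S)=\sum_i\mu_i$. Each child has $|S|-1$ elements, so
$$
\nu(S)\geq1+\sum_{i=1}^r\big[\mu_i\log_2\mu_i+|S|-\mu_i\big].
$$
By convexity, and since $\log_2r\leq r-1$ and $\mu\leq|S|$,
$$
\sum_{i=1}^r\mu_i\log_2\mu_i\geq\mu\log_2\mu-\mu\log_2r\geq\mu\log_2\mu-(r-1)|S|.
$$
Combining the two bounds gives (\ref{treebound}) for $S$. At the root $\mu(V)=|V|=n$, whence $|\Pref(\cI)|\geq\nu(V)\geq n\log_2n+1$. \qed

\subsection{Computing the representation}\label{app:alg}
We use two published results. A submodular function can be minimized in strongly polynomial time \cite{IFF,Sch}. A linear form can be maximized over the intersection of two base polytopes in strongly polynomial time, this being a special case of the submodular flow problem \cite{FT}.

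\paragraph{Basic operations.} The second result applies to $P=(B(f)-p)\cap(p-B(f))$. Indeed, these two sets are the base polytopes of the submodular functions
$$
S\mapsto f(S)-p(S)\qquad\hbox{and}\qquad S\mapsto p(S)+f(V\setminus S)-f(V).
$$
The first result allows us to compute, for $x\in B(f)$ and $v\in V$, the smallest tight set containing $v$. Taking unions of these sets in order of increasing size, and omitting repetitions, gives a maximal tight chain. So we can compute $d(x)$, and tell whether a vertex of $P$ is positive, negative or balanced.

\paragraph{Finding a balanced vertex.} We construct a path as in the proof of Lemma \ref{lem:half} and run bisection along it. Let $V=\{1,...,n\}$. For $1\leq i\leq n$ and $\tau\in[-2^i,2^i]$, define $c(i,\tau)\in\bR^n$ by
$$
c(i,\tau)_j=\left\{\begin{array}{rl}-2^j,&j<i,\\ \tau,&j=i,\\ 2^j,&j>i.\end{array}\right.
$$
Let $G(i,\tau)$ be the face of $P$ on which $\langle c(i,\tau),q\rangle$ is maximized. We claim that $\dim G(i,\tau)\leq1$, and that $G(i,\tau)$ is a vertex when $\tau$ is not an integer or $\tau=\pm2^i$.

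By Lemma \ref{lem:blocks} and section \ref{sec:master}, the direction space $Z$ of $G(i,\tau)$ consists of the vectors which sum to zero on every block of two partitions of $V$. Consider the bipartite multigraph whose nodes are these blocks and whose arcs are the elements of $V$, each directed from its block in the first partition to its block in the second. Then $Z$ is the space of circulations in this graph. The support of a nonzero circulation contains a cycle, and hence the support of a nonzero vector in $Z$ with entries in $\{0,\pm1\}$.

The form $c(i,\tau)$ vanishes on $Z$, while a nonempty signed sum of distinct powers of $2$ is nonzero. So $Z$ contains no nonzero vector with $z_i=0$, which gives $\dim Z\leq1$. For the same reason, $Z=\{0\}$ when $\tau=\pm2^i$. Finally, if $Z\neq\{0\}$, then $Z$ contains a vector $z$ with entries in $\{0,\pm1\}$ and $z_i=1$. In this case $\tau=-\sum_{j\neq i}c(i,\tau)_jz_j$ is an integer. The claim is proved.

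List the vertices $G(i,\tau)$ for $i=1,...,n$ and, for each $i$, for
$$
\tau=2^i-\tfrac12,\ 2^i-\tfrac32,\ ...,\ -2^i+\tfrac12.
$$
By the claim, the maximizer is constant on each open interval between consecutive integers. It also belongs to the optimal faces at both ends of this interval. Moreover, $c(i,-2^i)=c(i+1,2^{i+1})$. It follows that consecutive vertices in the list are equal or adjacent. Since $c(n,-2^n)=-c(1,2)$, the last vertex is the opposite of the first one.

If the first vertex is balanced, we are done. Otherwise the two ends of the list are of different kinds. Compute the vertex in the middle. Stop if it is balanced, and otherwise keep the half whose ends are of different kinds. By Lemma \ref{lem:half}, such ends are never consecutive, so the search stops at a balanced vertex. The list has fewer than $2^{n+2}$ entries. Hence we solve $O(n)$ linear problems over $P$, with objectives whose entries have $O(n)$ bits.

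\paragraph{The recursion.} We run the proof of Proposition \ref{prop:main}. The case $n\leq2$ is solved directly. The recursion has depth $O(\log n)$. By (\ref{dimsum}) and (\ref{balanced}), the quantities $|C|-1$ for the blocks $C$ at any one depth sum to at most $n-1$. So there are $O(n\log n)$ master problems in all. An induced function of an induced function is again of the form $A\mapsto f(S\cup A)-f(S)$, so each of its values takes two evaluations of $f$.

It remains to keep the protocols short. Suppose that the protocol for each block $C_j$ has at most $|C_j|$ orderings. For each $j$, split $[0,1]$ into intervals whose lengths are the entries of $\lambda^j$. The common refinement of these $k$ partitions has at most $n$ intervals. It defines a joint distribution, as required in Lemma \ref{lem:transfer}.i, with at most $n$ atoms. Lemma \ref{lem:transfer}.ii then yields at most $2n$ orderings. Gaussian elimination reduces their number to $n$, as in the usual proof of Carath\'eodory's theorem, and creates no new prefixes. \qed

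\end{document}
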